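\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Discontinuity of the hydrostatic Euler and singular Vlasov flows\\ at every unstable datum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
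We consider the two-dimensional hydrostatic Euler equations and, in any dimension, the kinetic incompressible Euler and Vlasov-Dirac-Benney equations. We prove that the flow is discontinuous, from $C^\infty$ to the space of distributions, at every datum whose velocity profile is spectrally unstable at one point. The datum need not be stationary, homogeneous or analytic. Arbitrarily small perturbations of it produce classical solutions whose spatial average moves by a fixed amount in an arbitrarily short time.
\end{abstract}

\section{Introduction}

This paper concerns the third of Hadamard's requirements for a well-posed Cauchy problem: besides existing and being unique, the solution should depend continuously on the data. For linear first-order systems, well-posedness forces hyperbolicity, by the Lax-Mizohata theorem. M\'etivier \cite{Me} proved a nonlinear version, in which a nonreal characteristic rules out \emph{H\"older} continuity of the flow; see also \cite{LNT,Mo,NT}. Han-Kwan and Nguyen \cite{HKN} obtained the same conclusion for the hydrostatic Euler equations and for two singular Vlasov equations, which are nonlocal. Their theorem leaves two questions open.

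\begin{itemize}
\item The solutions in \cite{HKN} amplify a large power of a small parameter into a small positive power of it, so they still converge in $L^2$ to the reference state. Does continuity itself fail?
\item The reference state in \cite{HKN} is analytic, stationary and independent of $x$. Is instability of a general datum at one point enough?
\end{itemize}

We answer both questions positively for the three equations. The data converge in every Sobolev space, and the solutions do not converge even as distributions.

Below, the regularity index $s$ and the weight index $m$ are integers or $\infty$. Membership or convergence with an infinite index means membership or convergence for all its finite values.

\subsection{Hydrostatic Euler equations}

On $\T\times(-1,1)$, with $\T=\R/\mathbb Z$, we consider
\begin{equation}\label{hydro}
\partial_t u+u\partial_xu+v\partial_zu+\partial_xp=0,\qquad \partial_xu+\partial_zv=0,\qquad v_{|z=\pm1}=0,
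\end{equation}
where $p=p(t,x)$. The vorticity is $\omega=\partial_zu$. A profile $U(z)$ is called \emph{unstable} if
\begin{equation}\label{rayleigh}
\int_{-1}^1\frac{dz}{(U(z)-c)^2}=0\qquad\text{for some $c$ with }\Im c>0.
\end{equation}
This is the condition for the linearization about $U$ to have a growing mode \cite{Re}. It holds for $\tanh(z/d_1)$ when $d_1$ is small \cite{CM}.

The problem is locally well-posed for analytic data \cite{KTVZ}, and in Sobolev spaces for convex profiles \cite{Br99,MW}. Near an unstable analytic shear flow, the flow is not H\"older continuous from $H^s$ to $L^2$ \cite{HKN}. Rotation was included by Ibrahim, Lin and Titi \cite{ILT}, and stratification by Bianchini, Coti Zelati and Ertzbischoff \cite{BCE}. The latter also obtain a discontinuity at an analytic steady state, when the density and vorticity are measured in $H^{1+\delta}$, $\delta>0$. Our first result is the following.

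\begin{theorem}[Discontinuity for the hydrostatic Euler equations]\label{t-hydro}
Let $4\le s\le\infty$, and let $u_0\in H^s(\T\times(-1,1))$ satisfy $\partial_x\int u_0\,dz=0$. Assume that $u_0(x_0,\cdot)$ is unstable for one $x_0\in\T$. Then there are $\Theta\in C_c^\infty(-1,1)$, times $t_l\to0$, and classical solutions $(u_l,v_l,p_l)$ of \eqref{hydro} on $[0,t_l]$, of class $C^l$ in $(x,z)$, such that
\[
u_l|_{t=0}\to u_0\ \text{ in }H^s,\qquad
\int_{\T}\int_{-1}^1\big(\omega_l(t_l,x,z)-\partial_zu_0(x,z)\big)\Theta(z)\,dz\,dx\ge1 .
\]
\end{theorem}

In particular, the flow has no modulus of continuity at $u_0$, whatever loss of derivatives is allowed and however short the time. The test function does not depend on $x$, so the jump is seen on the mean flow. The statement of \cite{HKN} on shrinking balls is recovered in Remark~\ref{r-HKN}.

\subsection{Kinetic incompressible Euler and Vlasov-Dirac-Benney equations}

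Let $d\ge1$ and $\kappa\in\{0,1\}$. On $\T^d\times\R^d$ we consider
\begin{equation}\label{vlasov}
\partial_tf+v\cdot\nabla_xf-\nabla_xp\cdot\nabla_vf=0,\qquad \int_{\R^d}f\,dv=1+\kappa p .
\end{equation}
This is the kinetic incompressible Euler system when $\kappa=0$, and the Vlasov-Dirac-Benney system when $\kappa=1$. Both are formal quasineutral limits of the Vlasov-Poisson system. A profile $F(v)$ is \emph{Penrose unstable} if
\begin{equation}\label{penrose}
\int_{\R^d}\frac{F(v)\,dv}{(\xi\cdot v-c)^2}=\kappa\qquad\text{for some $\xi\in\mathbb S^{d-1}$ and some $c$ with }\Im c>0 .
\end{equation}

For $\kappa=1$, Penrose stable data give a well-posed problem in Sobolev spaces \cite{HKR}, while unstable equilibria have unbounded unstable spectrum \cite{BN}. For both systems, the failure of H\"older continuity proved in \cite{HKN} was extended by Baradat \cite{Ba} to all unstable homogeneous equilibria, including measures. For the Vlasov-Poisson system, whose force is more regular, instability of order one is known near homogeneous equilibria \cite{HKH,BEH}. It takes a long time to develop. For \eqref{vlasov} we prove the following, where $\|f\|_{H^s_m}=\|\langle v\rangle^mf\|_{H^s(\T^d\times\R^d)}$ and $\langle v\rangle=\sqrt{1+|v|^2}$.

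\begin{theorem}[Discontinuity for the singular Vlasov equations]\label{t-vlasov}
Let $d+1\le s\le\infty$, $d+4\le m\le\infty$ and $0\le f_0\in H^s_m$. If $\kappa=0$, assume that $\int f_0\,dv=1$ and $\dv\int vf_0\,dv=0$. Assume that $f_0(x_0,\cdot)$ is Penrose unstable for one $x_0\in\T^d$. Then there are $\Theta\in C_c^\infty(\R^d)$, times $t_l\to0$, and classical solutions $f_l\ge0$ of \eqref{vlasov} on $[0,t_l]$, compactly supported and of class $C^l$ in $(x,v)$, such that
\[
f_l|_{t=0}\to f_0\ \text{ in }H^s_m,\qquad
\int_{\T^d}\int_{\R^d}\big(f_l(t_l,x,v)-f_0(x,v)\big)\Theta(v)\,dv\,dx\ge1 .
\]
\end{theorem}

The instability assumption cannot simply be dropped. For instance, $\|\omega-1\|_{L^2}$ is conserved by \eqref{hydro}, so the conclusion of Theorem~\ref{t-hydro} fails for $u_0=z$. We make no claim about marginally stable data.

\bigskip

The proof has three ingredients. First, for a frozen unstable profile, we construct a wave which starts from zero at time $-\infty$ and reaches a small amplitude $\eta$. The norms used for this follow Duchon and Robert \cite{DR}, and Albritton and Ogden \cite{AO}, who built unstable manifolds of constant states for non-hyperbolic systems in one dimension. Second, we chain about $\eta^{-2}$ such waves at finer and finer scales. Each moves the average by about $\eta^2$, and a martingale estimate shows that the total displacement stays bounded below as $\eta\to0$. As in Grenier's method \cite{Gr00}, the resulting approximate solution is computed to high order.

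Third, we correct the approximate solution. This cannot be done by an energy estimate for the Cauchy problem. We prescribe instead the velocities at the initial time and the densities at the final time. The resulting problem is coercive, by a differentiated form of the Lasry-Lions identity for mean field games \cite{LL}; see \cite{Br97,CMS} for related problems with a density constraint. Coercivity in $H^k$ requires $\eta$ to be small in terms of $k$, which is why we need many waves.

Section~\ref{s-abstract} carries this out for a multiphase system containing the three equations. Theorems~\ref{t-hydro} and~\ref{t-vlasov} are deduced in Sections~\ref{s-hydro} and~\ref{s-vlasov}.

\section{An abstract framework for discontinuity}\label{s-abstract}

We use the multiphase formulation of \cite{Za,Gr96,Br97}, which was applied to ill-posedness in \cite{Ba}. The phases are labelled by $a\in\cA$, and $\mu$ is a measure on $\cA$. The unknowns $\rho(t,x,a)>0$, $u(t,x,a)\in\R^d$ and $p(t,x)$, with $x\in\T^d$, solve
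\begin{gather}
\partial_t\rho+\dv(\rho u)=0,\qquad \partial_tu+u\cdot\nabla u+\nabla p=0,\label{phases}\\
\int_\cA\rho\,d\mu=1+\kappa p.\label{constraint}
\end{gather}
The operators $\nabla$ and $\dv$ act on the space variable.

Let $\mathcal M$ be the set of nonnegative measures on $\R$ that integrate $\langle v\rangle^3$. Convergence in $\mathcal M$ is tested against continuous functions that are $O(\langle v\rangle^3)$. Fix a unit vector $\xi$ parallel to a vector of $\mathbb Z^d$. Given a datum $(\rho_0,u_0)$ and a map $V\in\id+C^1_b(\R)$, we set
\[
\rho^V=\rho_0\,V'(\xi\cdot u_0),\qquad u^V=u_0+(V-\id)(\xi\cdot u_0)\,\xi .
\]
We denote by $\nu_x^V$ the image of the measure $\rho^V(x,\cdot)\mu$ under $a\mapsto\xi\cdot u^V(x,a)$. Finally, $\E_\theta$ is the mean over $\theta\in\R/2\pi\mathbb Z$, and $\Pi=1-\E_\theta$.

We consider a sequence of data $(\cA,\mu,\rho_0,u_0)$. Its index $l$ is omitted from the notation. We make the following assumptions.

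\begin{enumerate}
\item[\bf(H.1)] (\emph{Smooth irrotational phases}) $\cA$ is a closed ball of $\R^d$, and $d\mu=M(a)\,da$, with $M$ smooth on $\cA$ and positive in its interior. The functions $\rho_0>0$ and $u_0$ are smooth on $\T^d\times\cA$, and $\nabla u_0$ is symmetric.

\item[\bf(H.2)] (\emph{Compatibility}) If $\kappa=0$, then $\int\rho_0\,d\mu=1$ and $\dv\int\rho_0u_0\,d\mu=0$.

\item[\bf(H.3)] (\emph{Fast phases}) If $\kappa=1$, then $u_0=a$, $\rho_0\le1/8$, and $M=0$ on $\partial\cA$. Moreover, there are smooth functions $A_1(a),\dots,A_d(a)$ and a constant $\Lambda$, the latter independent of $l$, such that
\[
1\le A_j\le\Lambda,\qquad\mu(\cA)\le\Lambda,\qquad\sum_{j=1}^d\int_\cA\frac{|\partial_{a_j}(MA_j)|^2}{MA_j}\,da\le\frac1{16}.
\]

\item[\bf(H.4)] (\emph{Instability at one point}) As $l\to\infty$ and $x\to x_0$, $\nu_x^{\id}$ converges in $\mathcal M$ to a measure $\nu_*$. The function $D(\zeta)=\kappa-\int(v-\zeta)^{-2}\,d\nu_*(v)$ has a zero $c$ with $\Im c>0$.

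\item[\bf(H.5)] (\emph{An observable}) For each $l$ we are given a real functional $\Phi$ on $C(\cA;\R^{1+d})$, Lipschitz on bounded sets. The map $V\mapsto\Phi_x(V):=\Phi(\rho^V(x,\cdot),u^V(x,\cdot))$ is bounded in $C^3$ on $\{\|V-\id\|_{C^1_b}\le1\}$, uniformly in $(l,x)$. With $W_*(\theta,v)=-\Re\big(e^{\ii\theta}/(v-c)\big)$, we have
\[
\E_\theta\,\Phi_x''(\id)[W_*,W_*]\longrightarrow q>0\qquad\text{as }l\to\infty,\ x\to x_0 .
\]
\end{enumerate}

We work with a sequence because the data of Theorems~\ref{t-hydro} and~\ref{t-vlasov} must first be smoothed and truncated. Assumption {\bf(H.3)} will be obtained by adding an arbitrarily small mass of fast particles. Assumption {\bf(H.5)} says that $\Phi$ detects the mean quadratic effect of the growing mode.

\begin{theorem}\label{t-abstract}
Assume {\bf(H.1)}--{\bf(H.5)}. There are $\delta_0>0$ and $l_0$ with the following property. For all $l\ge l_0$, all $s,N\in\N$, and all small enough $\eps$ with $1/\eps\in\N$, the system \eqref{phases}--\eqref{constraint} has a solution on $[0,t_\eps]$, $t_\eps=O(\eps)$, with $\rho>0$, $(\rho,u)\in C^1_tC^s_{x,a}$ and $p\in C_tC^s_x$, such that
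\[
\|(\rho,u)|_{t=0}-(\rho_0,u_0)\|_{C^s}\le\eps^N,\qquad
\int_{\T^d}\Big[\Phi\big((\rho,u)(t_\eps,x,\cdot)\big)-\Phi_x(\id)\Big]dx\ge\delta_0 .
\]
\end{theorem}

The equations are invariant under dilations of $(t,x)$. After changing the period, we may therefore assume that $\xi\cdot x$ is well defined modulo $2\pi$. We keep the measure $dx$ normalized.

\subsection{Waves emanating from an unstable profile}

The function $D$ is holomorphic in the upper half-plane. It is not identically zero, since $\zeta^2(\kappa-D(\zeta))\to\nu_*(\R)$ as $\zeta\to\ii\infty$, and $\nu_*(\R)=1$ if $\kappa=0$. Fix $\gamma\in(0,\Im c)$ such that $D$ has no zero on the line $\Im\zeta=\gamma$.

Consider real functions $g(\tau,\theta)=\sum_jg_j(\tau)e^{\ii j\theta}$, with $g_j$ continuous on $(-\infty,0]$. With $[j]=\max(1,|j|)$, set
\[
\|g\|_{\A^m}=\sum_{j\in\mathbb Z}[j]^me^{|j|}\sup_{\tau\le0}e^{-\gamma[j]\tau}|g_j(\tau)|,\qquad m=0,1,
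\]
and write $\A=\A^1$. Since $[j+j']\le[j]+[j']$, multiplication is continuous in both Banach spaces. Also, $|\partial_\theta^jg|\le C_j\|g\|_{\A^0}e^{\gamma\tau}$ for all $j\ge0$.

For $v\in\R$, the operator $\partial_\tau+v\partial_\theta$ is inverted by
\[
(T_vg)_j(\tau)=\int_0^\infty e^{-\ii jv\sigma}g_j(\tau-\sigma)\,d\sigma,\qquad\|T_v\|_{\A^0\to\A}\le1/\gamma .
\]
Thus $K_v=T_v\partial_\theta$ is bounded on $\A$, uniformly in $v$. Both operators are smooth in $v$, and $\partial_vK_v=-K_v^2$.

For $P$ small in $\Pi\A$, the contraction principle gives a unique small solution $W=W(P,v)\in\Pi\A$ of
\begin{equation}\label{defW}
W=-K_v\big(P+\tfrac12W^2\big).
\end{equation}
It is smooth in $(P,v)$, with bounds uniform in $v$. Its derivative $r=\partial_vW$ satisfies $r=-K_v(W+rW)$. In other words,
\begin{equation}\label{wave}
\partial_\tau r+\partial_\theta\big((1+r)(v+W)\big)=0,\qquad\partial_\tau W+(v+W)\partial_\theta W+\partial_\theta P=0 .
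\end{equation}
So $(1+r,v+W)$ is the response of a phase of velocity $v$ to the potential $P$.

When $\kappa=0$, we replace \eqref{constraint} for the moment by its consequence $-\Delta p=\dv\dv\int\rho\,u\otimes u\,d\mu$. Put $\beta(v)=-v^2$ if $\kappa=0$, and $\beta(v)=1$ if $\kappa=1$. The equation for $P$ is then
\[
\cH(\nu,P):=P-\Pi\int(1+r)\,\beta(v+W)\,d\nu(v)=0 .
\]
Its linearization at $P=0$ is $\cL_\nu=1-\int(\beta K_v^2-\beta'K_v)\,d\nu$, which is norm continuous in $\nu\in\mathcal M$. The operator $K_v$ multiplies $e^{\ii(\theta-\zeta\tau)}$ by $(v-\zeta)^{-1}$. Hence $\cL_{\nu_*}$ multiplies it by
\begin{equation}\label{symbol}
D(\zeta)\quad(\kappa=1),\qquad -\zeta^2D(\zeta)\quad(\kappa=0).
\end{equation}
In particular $P_*=\Re\,e^{\ii(\theta-c\tau)}$, which lies in $\Pi\A$, satisfies $\cL_{\nu_*}P_*=0$. Note that $-K_vP_*=W_*$ at $\tau=0$.

\begin{lemma}\label{l-wave}
There is a neighbourhood $\mathcal V$ of $\nu_*$ such that, for $\nu\in\mathcal V$ and small $\eta\in\R$, the equation $\cH(\nu,P)=0$ has a solution $P=P(\nu,\eta)\in\Pi\A$ with
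\begin{equation}\label{wave-bounds}
\|P-\eta P_*\|_\A\le C|\eta|\big(|\eta|+\|\cL_\nu-\cL_{\nu_*}\|\big),\qquad
\|\partial_v^jW(P,v)\|_\A\le\frac{C_j|\eta|}{\langle v\rangle}\quad(j\ge0).
\end{equation}
At this solution, $d_P\cH$ has a bounded right inverse. If $\nu$ depends on parameters in such a way that $\cH$ is smooth, then $P$ and the right inverse are smooth in $\eta$ and in these parameters.
\end{lemma}

\begin{proof}
On the mode $j\ge1$, the operator $1-\cL_{\nu_*}$ is the convolution in time with $j\,\mathsf k(j\sigma)$, where
\[
\mathsf k(\sigma)=-\mathbf 1_{\sigma>0}\int\big(\sigma\beta(v)+\ii\beta'(v)\big)e^{-\ii v\sigma}\,d\nu_*(v).
\]
Recall Wiener's lemma: if $F\in L^1(\R)$ and $1-\widehat F$ has no real zero, then $(1-\widehat F)^{-1}-1$ is the Fourier transform of an $L^1$ function. By \eqref{symbol} and the choice of $\gamma$, it applies to $F=e^{-\gamma\sigma}\mathsf k$. So $\delta-\mathsf k$ has a convolution inverse $\delta+\mathsf m$ with $e^{-\gamma\sigma}\mathsf m\in L^1(\R)$, where $\delta$ is the Dirac mass.

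Define $\mathcal G$ on the mode $j\geq1$ by extending by zero to $\tau>0$, convolving with $\delta+j\,\mathsf m(j\sigma)$, and restricting to $\tau\le0$. Define it on negative modes by conjugation. Then $\mathcal G$ is bounded on $\Pi\A$. Since $\mathsf k$ is supported in $\sigma\ge0$, we have $\cL_{\nu_*}\mathcal G=1$.

We look for $P=\eta P_*+\mathcal GQ$. The equation becomes $Q=\cL_{\nu_*}P-\cH(\nu,P)$. The right-hand side vanishes at $P=0$, and its differential in $P$ has norm at most $\|\cL_\nu-\cL_{\nu_*}\|+C\|P\|_\A$. The contraction principle gives $Q$, the first bound in \eqref{wave-bounds}, and the smooth dependence. A right inverse is $\mathcal G(d_P\cH\circ\mathcal G)^{-1}$.

It remains to prove the decay in $v$. By \eqref{wave},
\[
\partial_\tau P=-\Pi\int\Big\{\partial_\theta\big[(1+r)(v+W)\beta(v+W)\big]+(1+r)\beta'(v+W)\partial_\theta P\Big\}d\nu .
\]
Third moments are bounded on $\mathcal V$, so $\|\partial_\tau P\|_{\A^0}\le C|\eta|$. The identity $vK_vP=P-T_v\partial_\tau P$ now gives $\|W\|_\A\le2\|K_vP\|_\A\le C|\eta|/\langle v\rangle$. Repeated differentiation of $r=-K_v(W+rW)$ gives $\|\partial_v^jW\|_\A\le C_j\|W\|_\A$.
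\end{proof}

\subsection{A cascade of waves}

A wave turns the state $(\rho^V,u^V)$ into a state of the same form, with $V$ replaced by $V+W\circ V$. We iterate this operation with a new angle at each step, and stop wherever $V$ has moved too far from the identity.

Let $0<\vartheta<1/4$. Let $B$ and $B'$ be the open balls with centre $x_0$ and radii $\vartheta$ and $\vartheta/2$. Recall that $H^3(\R)\subset C^2_b(\R)$. By {\bf(H.4)}, if $\vartheta$ is small and $l$ is large, then $\nu_x^V\in\mathcal V$ whenever $x\in B$ and $\|V-\id\|_{H^3}\le\vartheta$.

Let $0<\eta\ll\vartheta$ and $n=\lceil\eta^{-2}\rceil$. Write $X_i=(x,\theta_1,\dots,\theta_i)$. We define maps $V_i=V_i(X_i;\cdot)$ for $0\le i\le n$, starting from $V_0=\id$. Given $V_{i-1}$, choose a smooth function $\chi_i(X_{i-1})\in[0,1]$ such that
\begin{align*}
&\chi_i=1\quad\text{on }\{x\in B',\ \|V_{i-1}-\id\|_{H^3}\le\vartheta/4\},\\
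&\operatorname{supp}\chi_i\subset\mathcal O_i:=\{x\in B,\ \|V_{i-1}-\id\|_{H^3}<\vartheta/2\}.
\end{align*}
Let $P_i=P(\nu_x^{V_{i-1}},\eta\chi_i)$ on $\mathcal O_i$, and $P_i=0$ elsewhere. Then set
\begin{equation}\label{defV}
V_i=V_{i-1}+Y_i,\qquad Y_i(v)=W\big(P_i,V_{i-1}(v)\big)\big|_{\tau=0,\ \theta=\theta_i}.
\end{equation}
By induction and Lemma~\ref{l-wave}, $V_i$ is smooth in $(X_i,v)$, and $V_i-\id$ and its $v$-derivatives are $O(\langle v\rangle^{-1})$, uniformly in $X_i$. So $X_i\mapsto V_i-\id$ is continuous in $H^3$, and $\chi_{i+1}$ exists. From \eqref{wave-bounds} we also get
\begin{equation}\label{increment}
\E_{\theta_i}Y_i=0,\qquad\|Y_i\|_{H^3}\le C\eta\chi_i,\qquad\|V_i-\id\|_{H^3}\le\vartheta,
\end{equation}
with $C$ independent of $i,l,\eta$. The same bounds hold if $\tau=0$ in \eqref{defV} is replaced by any $\tau\le0$. Let $\E$ denote the mean over $X_n$.

\begin{lemma}\label{l-cascade}
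If $\vartheta$ is small enough, there are $\delta_0>0$ and $l_0$ such that, for all $l\ge l_0$ and all small $\eta$,
\[
\E\big[\Phi_x(V_n)-\Phi_x(\id)\big]\ge2\delta_0 .
\]
\end{lemma}

\begin{proof}
By \eqref{defW} and \eqref{wave-bounds}, with $\nu=\nu_x^{V_{i-1}}$,
\[
\|Y_i-\eta\chi_iW_*(\theta_i,\cdot)\|_{C^1_b}\le C\eta\chi_i\big(\eta+\vartheta+\|\cL_\nu-\cL_{\nu_*}\|\big).
\]
Expand $\Phi_x$ to second order at $V_{i-1}$. The linear term has zero mean in $\theta_i$, the remainder is $O(\eta^3\chi_i^3)$, and $\Phi_x''(V_{i-1})=\Phi_x''(\id)+O(\vartheta)$. For $\vartheta,\eta$ small and $l$ large, {\bf(H.4)} and {\bf(H.5)} therefore give
\begin{equation}\label{drift}
\E_{\theta_i}\Phi_x(V_i)-\Phi_x(V_{i-1})\ge\tfrac q4\,\eta^2\chi_i^2 .
\end{equation}
It remains to bound $\Sigma=\eta^2\sum_{i=1}^n\E\chi_i^2$ from below. By \eqref{increment}, the $Y_i$ are orthogonal in $L^2(dX_n;H^3)$, and $\E\|V_i-\id\|_{H^3}^2\le C\Sigma$. Chebyshev's inequality yields
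\[
\E\chi_i^2\ge|B'|-C\vartheta^{-2}\Sigma .
\]
We sum over $i$ and use $1\le n\eta^2\le2$. This gives $\Sigma\ge|B'|/(1+2C\vartheta^{-2})$, a bound independent of $\eta$ and $l$.
\end{proof}

\subsection{Approximate solutions}

From now on $l\ge l_0$ and an even integer $k\ge d+16$ are fixed. Constants $C$ may depend on $k$ and on the datum, but not on $\eta$, $n$ or $\eps$. Constants $C_*$ depend only on $d$ and $\Lambda$. Constants in $O(\cdot)$ may depend on everything except $\eps$, which is always chosen last. The letter $\Gamma$ stands for a power of $1/\eps$ whose exponent depends only on $k,n,d$. It may change from line to line.

The $i$-th wave will have phase $\theta_i=\xi\cdot x/\eps^{2i}$ and will live on $[t_{i-1},t_i]$, where $t_0=0$ and $t_i-t_{i-1}=\eps^{2i-1}$. In particular $t_n\le2\eps$. For a solution $(\bar\rho,\bar u,\bar p)$ of \eqref{phases}, we measure the failure of \eqref{constraint} by
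\[
\cF_0=-\dv\int\bar\rho\bar u\,d\mu\quad(\kappa=0),\qquad\cF_0=1+\bar p-\int\bar\rho\,d\mu\quad(\kappa=1).
\]

\begin{lemma}\label{l-app}
Let $N\in\N$. For small $\eps$, there is a solution $(\bar\rho,\bar u,\bar p)$ of \eqref{phases} on $[0,t_n]$, smooth in $(x,a)$, with $\bar p$ piecewise continuous in time, such that:
\begin{enumerate}
\item[(a)] $\bar u(0)=u_0$ and $\|\bar\rho(0)-\rho_0\|_{C^k}+\sup_t\|\cF_0\|_{C^k}\le\eps^N$. If $\kappa=0$, then $\int\bar\rho(t_n)\,d\mu=1$.
\item[(b)] At $t=t_n$ we have $(\bar\rho,\bar u)=(\rho^{V_n},u^{V_n})+O(\eps)$ uniformly, with $\theta_i=\xi\cdot x/\eps^{2i}$.
\item[(c)] $\frac12\min\rho_0\le\bar\rho\le2\max\rho_0$, $\ \|(\bar\rho,\bar u)\|_{C^{k+4}_{x,a}}\le\Gamma$, and $\int_0^{t_n}\|\nabla\bar u\|_{L^\infty}dt=O(1)$.
\item[(d)] In the variables $\tau=(t-t_n)/\eps^{2n}$, $y=x/\eps^{2n}$, we have, for $1\le j\le k+2$,
\begin{equation}\label{hardy-hyp}
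(1+|\tau|)\,|\nabla_y^j\bar u|+|\nabla_y^j\bar\rho|+|\nabla_y^j\nabla_a\bar u|+|\nabla_y^j\nabla_a^2\bar u|\le C\eta .
\end{equation}
If $\kappa=1$, then also $|\nabla_a\bar u-\mathrm{Id}|+|\nabla_a^2\bar u|\le C_*\vartheta$.
\end{enumerate}
\end{lemma}

We will use the following form of Gronwall's lemma twice. Consider a linear transport equation whose velocity $\bar u$ satisfies the bounds in (c), and whose zero-order coefficients are linear in $\nabla\bar u$. Then the $C^j_{x,a}$ norm of the solution is at most $\Gamma$ times the $C^j_{x,a}$ norms of the datum and of the source, the latter integrated in time. Indeed, a derivative $\partial_x^\alpha\partial_a^{\alpha'}$ is coupled to those with the same $(|\alpha|,|\alpha'|)$ only through $\nabla\bar u$. All other terms have lower total order, or the same total order and fewer $a$-derivatives, so one can argue by induction. For the equation of a perturbation of a Burgers or Hamilton-Jacobi solution, the quadratic terms lose no derivative along the perturbed characteristics. They are absorbed by a continuity argument when the data are bounded by a high power of $\eps$.

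\begin{proof}
\emph{Step 1: the formal system.} Put $\nabla_0=\nabla_x$ and $\nabla_i=\xi\partial_{\theta_i}+\eps^2\nabla_{i-1}$, so that $\nabla_i$ represents $\eps^{2i}\nabla$. On matrix-valued formal power series in $\eps$, define $\mathcal R_0=-\Delta^{-1}\dv\dv$ and
\[
\mathcal R_iG=\mathcal R_{i-1}\E_{\theta_i}G-(\nabla_i\cdot\nabla_i)^{-1}(\nabla_i\otimes\nabla_i):\Pi G .
\]
Here $\Pi$ acts in $\theta_i$, and $(\nabla_i\cdot\nabla_i)^{-1}$ is expanded in a Neumann series starting with $\partial_{\theta_i}^{-2}$. Then $-\nabla_i\cdot\nabla_i\mathcal R_iG=(\nabla_i\otimes\nabla_i):G$. Moreover $\Pi\mathcal R_iG=-\Pi(\xi\cdot G\xi)+O(\eps^2)$, and the terms of this expansion are local in $X_{i-1}$.

A \emph{state of level $i$} is a pair $(\rho,u)$ of formal series, with coefficients smooth in $(X_i,a)$ and with leading term $(\rho^{V_i},u^{V_i})$. If $\kappa=0$, we also require $\int\rho\,d\mu=1$ and $\nabla_i\cdot\int\rho u\,d\mu=0$. The datum is a state of level $0$.

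Suppose that a state of level $i-1$ is given. On $[t_{i-1},t_i]$ we use the two times
\[
t'=(t-t_{i-1})/\eps^{2i-1}\in[0,1],\qquad\tau_i=(t-t_i)/\eps^{2i}\in[-1/\eps,0].
\]
Then $\eps^{2i}\partial_t$ becomes $\partial=\partial_{\tau_i}+\eps\partial_{t'}$. We shall solve, in formal series,
\begin{equation}\label{formal}
\begin{gathered}
\partial\rho+\nabla_i\cdot(\rho u)=0,\qquad\partial u+u\cdot\nabla_iu+\nabla_ip=0,\\
p=\mathcal R_i\int\rho\,u\otimes u\,d\mu\quad(\kappa=0),\qquad p=\int\rho\,d\mu-1\quad(\kappa=1).
\end{gathered}
\end{equation}
The solution will be the sum of a \emph{background}, independent of $(\tau_i,\theta_i)$, and a \emph{layer}, whose coefficients are smooth functions of $(t',X_{i-1},a)$ with values in $\A$.

For the background, \eqref{formal} expresses $\partial_{t'}(\rho,u)$ as $\eps$ times an expression in $(\rho,u)$. We solve it by successive integrations, starting from the given state at $t'=0$. Its leading term is $(\rho^V,u^V)$, where $V=V_{i-1}$.

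\emph{Step 2: the layer.} Write $v=\xi\cdot u^V$, $W=W(P_i,v)$, $r=\partial_vW(P_i,v)$ and $\theta=\theta_i$. At order zero we take
\[
\rho=\rho^V(1+r),\qquad u=u^V+W\xi,\qquad\Pi p=P_i .
\]
This is a solution by \eqref{wave} and Lemma~\ref{l-wave}. At each order, $\E_\theta p$ is read from the second line of \eqref{formal}. It enters the first line only at higher orders.

At any positive order, the coefficients $(\rho',u',P')$ of the layer part of $(\rho,u,\Pi p)$ must solve
\begin{align*}
\big(\partial_{\tau_i}+(v+W)\partial_\theta\big)u'+(\xi\cdot u')\,\partial_\theta W\,\xi+\partial_\theta P'\,\xi&=F_1,\\
\partial_{\tau_i}\rho'+\partial_\theta\big((v+W)\rho'+\rho^V(1+r)\,\xi\cdot u'\big)&=F_2,\\
P'-\Pi\int\big[\rho'\beta(v+W)+\rho^V(1+r)\beta'(v+W)\,\xi\cdot u'\big]d\mu&=F_3 .
\end{align*}
Each term in the sources contains a layer coefficient of lower order. Hence $F_1,F_2$ are known smooth functions with values in $\A^0$, and $F_3$ is one with values in $\Pi\A$.

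Since $W$ is small, the first two equations are solved uniquely in terms of $P'$, by applying $T_v$ and summing a Neumann series. For $F_1=F_2=0$ the solution is $u'=(d_PW)P'\,\xi$ and $\rho'=\rho^V(d_Pr)P'$. The third equation thus becomes
\[
d_P\cH(\nu_x^V,P_i)\,P'=F_4,
\]
with $F_4$ known. Outside $\operatorname{supp}\chi_i$, all previous coefficients are independent of $\theta$ by induction, so $F_4=0$ there. We define $P'$ on $\mathcal O_i$ by the right inverse of Lemma~\ref{l-wave}, and extend it by zero. The new coefficients are smooth, and independent of $\theta$ outside $\operatorname{supp}\chi_i$. This solves \eqref{formal}.

\emph{Step 3: the constraint for $\kappa=0$.} Let $e=\int\rho\,d\mu-1$. From \eqref{formal},
\[
\partial e=-\nabla_i\cdot\int\rho u\,d\mu,\qquad\partial^2e=\nabla_i\cdot(e\nabla_ip).
\]
The background part of $e$ solves $\partial_{t'}^2e=\eps^2\nabla_{i-1}\cdot(e\nabla_{i-1}p)$ with zero Cauchy data, so it vanishes order by order. The first nonzero coefficient $e'\in\A$ of the layer part would then satisfy $e'=K_0T_0(e'\partial_\theta P_i)$. This forces $e'=0$, because $P_i$ is small. Hence $e=0$.

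For both values of $\kappa$, setting $t'=1$ and $\tau_i=0$ now gives a state of level $i$, by \eqref{defV}. We continue up to $i=n$.

\emph{Step 4: truncation.} Truncate all series at a large order $N'$ and substitute the values of $t',\tau_i,\theta_1,\dots,\theta_i$. This gives $(\rho_{\rm app},u_{\rm app},\bar p)$ on each $[t_{i-1},t_i]$. The errors in \eqref{phases}, and the quantity $\cF_0$, are at most $\Gamma\eps^{N'}$ in $C^{k+6}$. The mismatches at $t_0,\dots,t_{n-1}$ are at most $\Gamma e^{-\gamma/\eps}$. The constraint \eqref{constraint} is linear, so it holds exactly.

The background does not depend on $\theta_i$, and $|\tau_i|\le1/\eps$. Therefore, on $[t_{i-1},t_i]$ and for $1\le j\le k+2$,
\[
|\nabla_i^ju_{\rm app}|\le\big(C\eta+O(\eps)\big)e^{\gamma\tau_i}+O(\eps^2)\le\frac{C\eta}{1+|\tau_i|}.
\]
The first inequality gives $\int\|\nabla u_{\rm app}\|_{L^\infty}dt=O(1)$. The second gives the bound on the first term of \eqref{hardy-hyp}, because $\nabla_y=\eps^{2(n-i)}\nabla_i$ and $1+|\tau|\le2\eps^{-2(n-i)}(1+|\tau_i|)$. The other statements in (b)--(d) are read on the leading term, using \eqref{wave-bounds} and \eqref{increment}. The constants in (d) involve at most two derivatives of $V_{i-1}$, so they are independent of $n$.

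Finally, let $\bar u$ be the exact solution of the second equation in \eqref{phases}, with potential $\bar p$ and datum $u_0$. Let $\bar\rho$ solve the first equation backward from $\rho_{\rm app}(t_n)$. By the Gronwall argument above, they exist on $[0,t_n]$ and differ from $(\rho_{\rm app},u_{\rm app})$ by at most $\Gamma\eps^{N'}$ in $C^{k+4}$. The exponent in $\Gamma$ is independent of $N'$, so it suffices to take $N'$ large.
\end{proof}

\subsection{Exact solutions}

\begin{proposition}\label{p-exact}
Let $\vartheta$ be small in terms of $d$ and $\Lambda$ only. Let $\eta$ be small in terms of $k$ and the datum, and let $N$ be large. For small $\eps$, the system \eqref{phases}--\eqref{constraint} has a solution on $[0,t_n]$, with $(\rho,u)\in C^1_tC^{k/2}_{x,a}$ and $p\in C_tC^{k/2}_x$, such that
\[
\sup_t\|(\rho,u)-(\bar\rho,\bar u)\|_{C^{k/2}}\le\eps^{N/2}.
\]
\end{proposition}

\begin{proof}
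We work in the variables $(\tau,y)$ of Lemma~\ref{l-app}(d), with $\tau\in I=[-S,0]$ and $S=t_n/\eps^{2n}$. This changes all norms by at most a factor $\Gamma$. Below, $\partial^\alpha$ is a derivative in $y$, and $|g|_j$ is the $C^j_{y,a}$ norm at a fixed time. We set $\ell=k/2+2$ and
\[
\|g\|_j^2=\sum_{|\alpha|\le j}\iint|\partial^\alpha g|^2\,dy\,d\mu,\qquad
(g,g')_k=\sum_{|\alpha|\le k}\int_I\iint\partial^\alpha g\cdot\partial^\alpha g'\,dy\,d\mu\,d\tau .
\]

\emph{Step 1: reduction to a scalar equation.} The unknown is a function $h(\tau,y)$ in the Hilbert space $H=L^2(I;H^k)$. If $\kappa=0$, we restrict $H$ to functions with zero mean in $y$. Let $\mathcal B=\{\|h\|_H\le\eps^{N/2}\}$. For $h\in\mathcal B$, we solve forward in time
\begin{equation}\label{HJ}
\partial_\tau\phi+\bar u\cdot w+\tfrac12|w|^2+\kappa h=0,\qquad w=\nabla\phi+(1-\kappa)\nabla h,\qquad\phi(-S)=0 .
\end{equation}
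The matrix $\nabla\bar u$ is symmetric, since it is so initially. Hence $u=\bar u+w$ solves the second equation in \eqref{phases}, with
\begin{equation}\label{pressure}
p=\bar p+\kappa h-(1-\kappa)\partial_\tau h .
\end{equation}
We then solve backward in time for $\rho=\bar\rho+\sigma$:
\begin{equation}\label{sigma}
\partial_\tau\sigma+\dv(\sigma u+\bar\rho w)=0,\qquad\sigma(0)=\sigma_1(0).
\end{equation}
Here $\sigma_1=0$ if $\kappa=0$. If $\kappa=1$, let $b_j=\partial_{a_j}\bar u$, let $\hat b_j$ be the columns of the cofactor matrix of $(b_1,\dots,b_d)$, and set
\[
\sigma_1=\sum_jA_j\,\partial_{a_j}(\hat b_j\cdot w).
\]
We have $H^k\subset C^{\ell+5}$. By the Gronwall argument, for $N$ large these solutions exist on $I$, and
\begin{equation}\label{low}
\sup_I\big(|\phi|_{\ell+4}+|\sigma|_{\ell+2}+|\sigma_1|_{\ell+2}\big)+\Big(\int_I|w|_{\ell+3}^2\,d\tau\Big)^{1/2}\le\Gamma\|h\|_H .
\end{equation}
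In particular $\rho>0$. Differences of solutions satisfy linear transport equations, so $(\phi,\sigma)$ depends continuously on $h$ in the uniform norm. By interpolation it does so in $C^1_{y,a}$. Define
\[
\cF(h)=-\dv\int\rho u\,d\mu\quad(\kappa=0),\qquad\cF(h)=1+\bar p+h-\int\rho\,d\mu\quad(\kappa=1).
\]
This map is continuous from $\mathcal B$ to $L^2$, and $\|\cF(0)\|_H\le\Gamma\eps^N$. We want to solve $\cF(h)=0$. The main point is that, for smooth $h\in\mathcal B$,
\begin{equation}\label{coercive}
\big(\cF(h)-\cF(0),h\big)_H\ge\Gamma^{-1}\|h\|_H^2 .
\end{equation}
For such $h$, all functions above are smooth in $(y,a)$. Put $\cE^2=(w,w)_k+\kappa\|h\|_H^2$.

Let $D_\tau=\partial_\tau+u\cdot\nabla$. Suppose that $D_\tau g=F$ and $j\le k$, or that $D_\tau g+g\dv u=F$ and $j\le k-1$. Then
\begin{equation}\label{transport}
\Big|\frac d{d\tau}\|g\|_j\Big|\le\Big(\frac{C\eta}{1+|\tau|}+C|w|_\ell\Big)\|g\|_j+C|g|_\ell\|w\|_k+\|F\|_j .
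\end{equation}
This is the usual energy estimate. The commutators with $\bar u$ are bounded by \eqref{hardy-hyp}. In each commutator with $w$, one of the two factors carries at most $\ell$ derivatives.

\emph{Step 2: a new density.} We claim that $\sigma_2=\sigma-\sigma_1$ solves
\begin{equation}\label{sigma2}
\partial_\tau\sigma_2+\dv(\sigma_2u+G)=Q,\qquad\sigma_2(0)=0,
\end{equation}
where $G=\bar\rho w$ and $Q=0$ if $\kappa=0$, while for $\kappa=1$
\begin{equation}\label{defG}
G=\bar\rho w-\sum_jA_j\big[(\hat b_j\cdot w)\,b_j+h\,\partial_{a_j}\hat b_j\big],
\end{equation}
and
\begin{equation}\label{boundQ}
\Big(\int_I\|Q\|_{k-1}^2\,d\tau\Big)^{1/2}\le\eps\,\cE,\qquad|(Q,\phi)_k|\le\eps\,\cE^2 .
\end{equation}
The purpose of $\sigma_1$ is to reverse the sign of $G\cdot w$ when $\kappa=1$. It is modelled on the Pestov identity of integral geometry.

Only the case $\kappa=1$ needs a proof. Let $\bar D=\partial_\tau+\bar u\cdot\nabla$. Differentiating the equation of $\bar u$ in $a_j$ gives $\bar Db_j=-b_j\cdot\nabla\bar u$. Since $\nabla\bar u$ is symmetric, the cofactors satisfy
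\[
\bar D\hat b_j=\hat b_j\cdot\nabla\bar u-\hat b_j\dv\bar u .
\]
It follows that $\dv\hat b_j$ solves the continuity equation with velocity $\bar u$. It vanishes initially, so $\dv\hat b_j=0$. By \eqref{HJ}, $D_\tau w_m=-\partial_m\bar u\cdot w-\partial_mh$. Hence $g_j=\hat b_j\cdot w$ satisfies
\[
D_\tau g_j+g_j\dv\bar u=-\hat b_j\cdot\nabla h+(w\cdot\nabla\hat b_j)\cdot w .
\]
Differentiating in $a_j$, we obtain
\begin{gather*}
(D_\tau+\dv u)\,\partial_{a_j}g_j=-\dv\big(g_jb_j+h\,\partial_{a_j}\hat b_j\big)+Q_j,\\
Q_j=\partial_{a_j}\big[(w\cdot\nabla\hat b_j)\cdot w\big]-\partial_{a_j}w\cdot\nabla g_j+(\dv w)\,\partial_{a_j}g_j .
\end{gather*}
This is \eqref{sigma2}--\eqref{defG}, with $Q=-\sum_jA_jQ_j$.

The term $Q$ is a quadratic form in $(w,\nabla w,\nabla\nabla_a\phi)$. Since $D_\tau\partial_{a_j}\phi=-b_j\cdot w$, the estimate \eqref{transport} gives $\sup_I\|\nabla_a\phi\|_k\le\Gamma\cE$. Together with \eqref{low}, this bounds the first quantity in \eqref{boundQ} by $\Gamma\eps^{N/2}\cE$, and $\|Q\|_{L^1}$ by $\Gamma\cE^2$. In $(Q,\phi)_k$ we integrate by parts once when $\alpha\neq0$, and use $|\phi|\le\Gamma\eps^{N/2}$ when $\alpha=0$. This proves \eqref{boundQ} for $N$ large.

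\emph{Step 3: a Hardy estimate.} By Lemma~\ref{l-app}, $(G,G)_k\le C\cE^2$. Take $\eta$ so small that $C\eta\le1/4$ in \eqref{transport}. Then \eqref{sigma2}, \eqref{low} and \eqref{boundQ} give
\[
\|\sigma_2(\tau)\|_{k-1}\le\int_\tau^0\Big(\frac{1+|\tau|}{1+|\tau'|}\Big)^{1/4}Y(\tau')\,d\tau',\qquad\|Y\|_{L^2(I)}\le C\cE .
\]
The operator $Y\mapsto t^{-3/4}\int_0^tt'^{-1/4}Y(t')\,dt'$ has norm at most $4$ on $L^2(0,\infty)$, by Hardy's inequality. Therefore
\begin{equation}\label{hardy}
\int_I\frac{\|\sigma_2\|_{k-1}^2}{(1+|\tau|)^2}\,d\tau\le C\cE^2,\qquad\sup_I\|\sigma_2\|_{k-1}\le\Gamma\cE .
\end{equation}
The constant $C$ depends neither on $S$ nor on the number of waves.

\emph{Step 4: proof of \eqref{coercive}.} The quantity $\sum_{|\alpha|\le k}\iint\partial^\alpha\sigma_2\,\partial^\alpha\phi\,dy\,d\mu$ vanishes at both ends of $I$. Integrating its time derivative, we find
\begin{equation}\label{LL}
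(1-\kappa)(\sigma_2u+G,\nabla h)_k+\kappa(\sigma_2,h)_k=(G,w)_k+(Q,\phi)_k+R,
\end{equation}
where
\[
R=(\sigma_2u,w)_k-\big(\sigma_2,\bar u\cdot w+\tfrac12|w|^2\big)_k .
\]
For $\alpha=0$, the integrand of $R$ is $\frac12\sigma_2|w|^2$. For $\alpha\ne0$, the two terms $\partial^\alpha\sigma_2\,u\cdot\partial^\alpha w$ cancel. In what is left of the second product, $w$ carries at most $k-1$ derivatives, and we move one derivative off $\partial^\alpha\sigma_2$. After this, $\sigma_2$ carries at most $k-1$ derivatives everywhere, and $w$ at most $k$.

Each term containing $\bar u$ contains it differentiated. It is thus bounded by $C\eta\int_I(1+|\tau|)^{-1}\|\sigma_2\|_{k-1}\|w\|_k\,d\tau$. Each other term is cubic and has a factor with at most $\ell$ derivatives. By \eqref{low} and \eqref{hardy},
\[
|R|\le\big(C\eta+\Gamma\eps^{N/2}\big)\cE^2 .
\]

Suppose that $\kappa=0$. The left-hand side of \eqref{LL} is $(\cF(h)-\cF(0),h)_H$. Also $(G,w)_k\ge(\frac12\min\rho_0-C\eta)\cE^2$. For small $\eta$, the right-hand side of \eqref{LL} is therefore at least $\frac14(\min\rho_0)\cE^2$. Integrating \eqref{HJ} in time gives $\sup_I\|\phi\|_k\le\Gamma\cE$. Since $\nabla h=w-\nabla\phi$, Poincar\'e's inequality gives $\|h\|_H\le\Gamma\cE$. This proves \eqref{coercive}.

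Suppose that $\kappa=1$. Then
\[
\big(\cF(h)-\cF(0),h\big)_H=\|h\|_H^2-(\sigma_1,h)_k-(\sigma_2,h)_k .
\]
Put $E_A^2=\sum_j(A_jw_j,w_j)_k\ge(w,w)_k$. By Lemma~\ref{l-app}(d), $b_j$ and $\hat b_j$ are within $C_*\vartheta$ of the $j$-th basis vector, and $|\nabla_a\hat b_j|\le C_*\vartheta$. The $y$-derivatives of these coefficients are bounded by $C\eta$. Since $\bar\rho\le1/4$, we get
\[
-(G,w)_k\ge\tfrac34E_A^2-(C_*\vartheta+C\eta)\cE^2 .
\]
Next, $\int\sigma_1\,d\mu=-\sum_j\int\partial_{a_j}(MA_j)\,g_j\,da$. By {\bf(H.3)} and the Cauchy-Schwarz inequality,
\[
|(\sigma_1,h)_k|\le\tfrac14\|h\|_HE_A+(C_*\vartheta+C\eta)\cE^2 .
\]
With \eqref{LL}, this yields
\[
\big(\cF(h)-\cF(0),h\big)_H\ge\tfrac78\|h\|_H^2+\tfrac58E_A^2-(C_*\vartheta+C\eta+2\eps)\cE^2\ge\tfrac12\cE^2 .
\]
So \eqref{coercive} holds again. The smallness required of $\vartheta$ involves only $C_*$.

\emph{Step 5: solving $\cF(h)=0$.} We use Galerkin approximations, as in Kato's treatment of locally coercive equations \cite{Ka}. Let $H_m\subset H$ consist of the functions that are polynomials in $\tau$ and trigonometric polynomials in $y$, of degree at most $m$. By \eqref{coercive}, $(\cF(h),h)_H\ge0$ on a sphere of $H_m$ of radius $\Gamma\eps^N$, which lies well inside $\mathcal B$. Brouwer's theorem gives $h_m\in H_m$, with $\|h_m\|_H\le\Gamma\eps^N$, such that $\cF(h_m)$ is orthogonal to $H_m$ in $H$. It is then also orthogonal to $H_m$ in $L^2$, since $\sum_{|\alpha|\le k}(-1)^{|\alpha|}\partial^{2\alpha}$ is a bijection of $H_m$. Along a subsequence, $h_m\rightharpoonup h$ in $H$.

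Let $\kappa=1$. The functions $\phi,\sigma$ associated with $h_m$ satisfy \eqref{low}, and are equicontinuous in time by their equations. By Ascoli's theorem we can pass to the limit in \eqref{HJ} and \eqref{sigma}. We obtain $\cF(h)=0$, that is, $p=\int\rho\,d\mu-1$.

Let $\kappa=0$. For smooth $h',h''\in\mathcal B$, we integrate the time derivative of $\iint(\rho'-\rho'')(\phi'-\phi'')\,dy\,d\mu$, with obvious notation. This gives the Lasry-Lions identity
\[
\big(\cF(h')-\cF(h''),h'-h''\big)_{L^2}=\int_I\iint\frac{\rho'+\rho''}2\,|u'-u''|^2\,dy\,d\mu\,d\tau\ge0 .
\]
We conclude by Minty's argument. Take $h''=h_m$ and $h'\in\mathcal B\cap\bigcup_jH_j$, and let $m\to\infty$. We get $(\cF(h'),h'-h)_{L^2}\ge0$. By continuity this holds for all $h'\in\mathcal B$. Letting $h'$ tend to $h$ along every line gives $\cF(h)=0$.

It follows that $\int\rho\,d\mu$ is constant in time. It equals $1$ by Lemma~\ref{l-app}(a). The equation $\cF(h)=0$ then reads
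\[
\Delta h=-\dv\int\rho\,(\bar u+\nabla\phi)\,d\mu=\cF(0)-\dv\int(\sigma\bar u+\rho\nabla\phi)\,d\mu .
\]
So $h$ is continuous in time with values in $C^{\ell+2}$, with norm at most $\Gamma\eps^N$. The functions $\rho$, $\bar u$, $\nabla\phi$ are now Lipschitz in time with values in $C^\ell$, and hence so is $h$. Thus \eqref{pressure} defines a bounded function, and \eqref{phases} holds. Consequently $-\Delta p=\dv\dv\int\rho\,u\otimes u\,d\mu$. We normalize $p$ to have zero mean.

In both cases, $p$ is continuous in time with values in $C^\ell$. The equations then give $(\rho,u)\in C^1_\tau C^{\ell-1}_{y,a}$. Finally, $\sigma$ and $w$ are bounded by $\Gamma\eps^N$ in $C^\ell$. This proves the proposition for $N$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-abstract}]
Choose $\vartheta$ small enough for Lemma~\ref{l-cascade} and Proposition~\ref{p-exact}. This fixes $\delta_0$ and $l_0$. Given $l\ge l_0$ and $s$, choose an even $k\ge\max(2s,d+16)$, then $\eta$, and then the order of approximation in Lemma~\ref{l-app}. Proposition~\ref{p-exact} provides a solution on $[0,t_n]$, $t_n\le2\eps$, with the required initial bound.

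By Lemma~\ref{l-app}(b), its observable at time $t_n$ is $\Phi_x(V_n)+O(\eps)$, evaluated at $\theta_i=\xi\cdot x/\eps^{2i}$. For every continuous function $\Psi(X_n)$,
\[
\int\Psi\big(x,\xi\cdot x/\eps^2,\dots,\xi\cdot x/\eps^{2n}\big)\,dx\longrightarrow\E\Psi\qquad\text{as }\eps\to0,
\]
as one checks on trigonometric polynomials. Lemma~\ref{l-cascade} concludes the proof.
\end{proof}

\section{Discontinuity for the hydrostatic Euler equations}\label{s-hydro}

We prove Theorem~\ref{t-hydro} by applying Theorem~\ref{t-abstract} with
\[
d=1,\qquad\kappa=0,\qquad\xi=1,\qquad\cA=[-1,1],\qquad d\mu=\tfrac12\,da,\qquad\rho_0=1 .
\]

\subsection{Reduction to the multiphase system}

We use the semi-Lagrangian change of variables of \cite{Za,Br99}. Given a solution of \eqref{phases}--\eqref{constraint} with $\rho>0$, set
\[
Z(t,x,a)=-1+\int_{-1}^a\rho(t,x,a')\,da' .
\]
By \eqref{constraint}, $a\mapsto Z$ is a diffeomorphism of $[-1,1]$. Define the Eulerian velocity by
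\[
u^E(t,x,Z)=u(t,x,a),\qquad v^E(t,x,Z)=\partial_tZ+u\,\partial_xZ .
\]
Then $v^E=0$ at $z=\pm1$. The chain rule gives
\[
(\partial_t+u^E\partial_x+v^E\partial_z)u^E=\partial_tu+u\partial_xu,\qquad
\rho\,(\partial_xu^E+\partial_zv^E)=\partial_t\rho+\partial_x(\rho u).
\]
So $(u^E,v^E,p)$ solves \eqref{hydro}.

Choose smooth functions $u_{0,l}\to u_0$ in $H^s$. After subtracting a function of $x$, we may assume that $\partial_x\int u_{0,l}\,dz=0$. The data $(1,u_{0,l})$ satisfy {\bf(H.1)} and {\bf(H.2)}, and {\bf(H.3)} is void. The convergence is uniform, so {\bf(H.4)} follows from \eqref{rayleigh} for $U=u_0(x_0,\cdot)\in C^2([-1,1])$.

\subsection{The change in the mean flow}

For $\Theta\in C_c^\infty(-1,1)$, let
\[
\Phi(\rho,u)=-\int_{-1}^1\rho\,u\,\Theta'(Z)\,da .
\]
On solutions, this equals $\int\omega\,\Theta\,dz$. The formula shows that $\Phi_x$ has the regularity required in {\bf(H.5)}. It also shows that $\Phi_x''(\id)[W_*,W_*]$ depends continuously on the velocity profile, in the uniform norm. So the limit $q$ exists and can be computed on the profile $U$.

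Let $V=\id+Y$ with $Y$ small, and let $\zeta(a)=\int_{-1}^aY'(U(a'))\,da'$. After an integration by parts, the value of the observable is
\[
\int_{-1}^1U'\,(1+\zeta')\,\Theta(a+\zeta)\,da .
\]
Its second variation is $\int U'(\zeta^2\Theta')'\,da=-\int U''\zeta^2\Theta'\,da$. This is a form of Taylor's formula for the mean flow induced by a wave \cite{Ta}. Taking $Y=W_*$ and averaging in $\theta$, we get
\[
q=-\frac12\int_{-1}^1U''\,|J|^2\,\Theta'\,da,\qquad J(a)=\int_{-1}^a\frac{da'}{(U(a')-c)^2}.
\]
The zeros of $J$ are isolated, because $J'$ does not vanish. Moreover $U''\not\equiv0$. Indeed, for an affine profile the integral in \eqref{rayleigh} equals $2/[(U(1)-c)(U(-1)-c)]$, which is not zero. Hence $U''|J|^2$ is not identically zero. It vanishes at $a=-1$, so it is not constant. We can therefore choose $\Theta$ with $q>0$, and {\bf(H.5)} holds.

\subsection{Conclusion}

For each $l\ge l_0$, apply Theorem~\ref{t-abstract} with regularity index $l+2$. Take $\eps$ so small that $t_\eps\le1/l$ and that the Eulerian datum is within $1/l$ of $u_{0,l}$ in $C^l$. The resulting solution satisfies
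\[
\iint\big(\omega(t_\eps)-\partial_zu_{0,l}\big)\Theta\,dz\,dx\ge\delta_0 .
\]
Since $u_{0,l}\to u_0$, Theorem~\ref{t-hydro} follows after replacing $\Theta$ by $2\Theta/\delta_0$ and discarding the first terms of the sequence. \qed

\begin{remark}\label{r-HKN}
For a smooth unstable shear flow $U$, a single wave is already an exact solution. Take $P=P(\nu_*,\eta)$ and $v=U(a)$. By \eqref{wave} and Step~3 of Lemma~\ref{l-app}, $(1+r,U+W)$ solves the multiphase system for $\tau\le0$. By \eqref{drift}, its vorticity $\omega(\tau,\theta,z)$ differs from $U'$ at some point $(0,\theta_0,z_0)$ with $|z_0|<1$. For any $t_\eps>0$, the rescaled vorticity
\[
\omega_\eps(t,x,z)=\omega\big(2\pi(t-t_\eps)/\eps,\ \theta_0+2\pi x/\eps,\ z\big)
\]
satisfies $\|\omega_\eps(0)-U'\|_{H^s}\le C_s\eps^{-s}e^{-2\pi\gamma t_\eps/\eps}$. If $t_\eps\ge\eps$ and $k\in\N$, the $L^2$ norm of $\omega_\eps-U'$ on $[0,t_\eps]\times B(0,\eps^k)\times B(z_0,\eps^k)$ is at least a constant times $\eps^{k+1}$. Taking $t_\eps$ to be a large multiple of $\eps|\log\eps|$ gives \cite[Theorem 1.1]{HKN} for every such $U$.
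\end{remark}

\section{Discontinuity for the singular Vlasov equations}\label{s-vlasov}

We now prove Theorem~\ref{t-vlasov}. By Sobolev embedding, $f_0$ is continuous and $f_0\le C\langle v\rangle^{-d-4}$. By Hurwitz's theorem, the set of directions $\xi$ for which $f_0(x_0,\cdot)$ satisfies \eqref{penrose} is open. We choose $\xi$ in this set, parallel to a vector of $\mathbb Z^d$. The phases are labelled by their velocity in the reference datum, so that $u_0=a$.

\subsection{Approximation of the datum}

By truncation and mollification, choose smooth compactly supported functions $g_l\ge0$ with $g_l\to f_0$ in $H^s_m$.

If $\kappa=0$, we restore the constraints as follows. First divide $g_l$ by $\int g_l\,dv$, which tends to $1$ in $H^s$. Then solve $\Delta\psi_l=\dv\int vg_l\,dv$, so that $\nabla\psi_l\to0$ in $H^s$. Fix an even function $0\le m_1\in C_c^\infty(\R^d)$, supported in the unit ball, with $\int v\otimes v\,m_1\,dv=\mathrm{Id}$. Add to $g_l$ the nonnegative function
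\[
\big(\|\nabla\psi_l\|_{L^\infty}-v\cdot\nabla\psi_l\big)\,m_1(v).
\]
The current is now divergence free, and the density is a constant tending to $1$.

For both values of $\kappa$, choose $C_0$ such that $m_0(a)=C_0\langle a\rangle^{-d-1}\ge16\,g_l(x,a)$ for all $l$. For $\lambda\ge1$, set
\begin{align*}
M_0(a)&=m_0(a)+\lambda^{1-d}m_0(a/\lambda),\\
M_j(a)&=m_0(a_1,\dots,a_j/\lambda,\dots,a_d)+\lambda^{1-d}m_0(a/\lambda),\qquad1\le j\le d,
\end{align*}
and $A_j=M_j/M_0$. Since $m_0$ is radially decreasing, $1\le A_j\le1+\lambda^{d-1}$. The functional $F\mapsto\int|\partial_jF|^2/F$ is subadditive on positive functions. By scaling,
\[
\sum_j\int\frac{|\partial_jM_j|^2}{M_j}\,da\le\frac2\lambda\int\frac{|\nabla m_0|^2}{m_0}\,da .
\]
We fix $\lambda$ so that the right-hand side is at most $1/64$.

Let $0\le\chi\le1$ be smooth, equal to $1$ on $\{|a|\le1/2\}$, and positive exactly on $\{|a|<1\}$. Choose $R_l\to\infty$ such that $g_l$ is supported in $\{|a|\le R_l/2\}$. Define
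\[
\cA=\{|a|\le R_l\},\qquad M=\chi(a/R_l)^2M_0,\qquad\rho_0=g_l/M_0+\delta_l .
\]
Here $\delta_l>0$ tends to zero so fast that $\delta_lM\to0$ in $H^s_m$. If $\kappa=0$, we also divide $\rho_0$ by the constant $\int\rho_0\,d\mu$, which tends to $1$. Then $f_{0,l}:=\rho_0M\to f_0$ in $H^s_m$.

Assumptions {\bf(H.1)} and {\bf(H.2)} hold by construction. For large $l$ we have $\rho_0\le1/8$ and
\[
\sum_j\int\frac{|\partial_j(MA_j)|^2}{MA_j}\,da\le\frac2{64}+\frac{C}{R_l^2}\le\frac1{16}.
\]
Since $\mu(\cA)\le\int M_0\,da$, this gives {\bf(H.3)}. Assumption {\bf(H.4)} follows from \eqref{penrose} and dominated convergence, because $f_{0,l}\le C\langle a\rangle^{-d-4}$.

\subsection{The change in the mean distribution}

For $\Theta\in C_c^\infty(\R^d)$, let $\Phi(\rho,u)=\int\rho\,\Theta(u)\,d\mu$. Then
\[
\Phi_x(\id+Y)=\int f_{0,l}(x,a)\,\big(1+Y'(\xi\cdot a)\big)\,\Theta\big(a+Y(\xi\cdot a)\,\xi\big)\,da .
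\]
This has the regularity required in {\bf(H.5)}. With $\partial_\xi=\xi\cdot\nabla_a$, its second variation is $\int f_{0,l}\,\partial_\xi(Y^2\partial_\xi\Theta)\,da$. Therefore
\[
q=\frac12\int f_0(x_0,a)\,\partial_\xi\Big(\frac{\partial_\xi\Theta}{|\xi\cdot a-c|^2}\Big)\,da .
\]
One recognizes the diffusion operator of the quasilinear theory of plasmas.

Suppose that $q=0$ for all $\Theta$. Then $F=f_0(x_0,\cdot)$ satisfies $\partial_\xi(|\xi\cdot a-c|^{-2}\partial_\xi F)=0$ in the sense of distributions. Since $|\xi\cdot a-c|^2$ is a quadratic polynomial in $\xi\cdot a$, this implies $\partial_\xi^4F=0$. As $F\in L^2$, we get $F=0$. This contradicts \eqref{penrose} if $\kappa=1$, and the normalization if $\kappa=0$. So we can choose $\Theta$ with $q>0$, and {\bf(H.5)} holds.

\subsection{Conclusion}

For large $l$, apply Theorem~\ref{t-abstract} with regularity index $l+2$. Let $f(t,x,\cdot)$ be the image of the measure $\rho(t,x,a)M(a)\,da$ under $a\mapsto u(t,x,a)$. By \eqref{phases}--\eqref{constraint}, $f$ is a nonnegative, compactly supported weak solution of \eqref{vlasov}, and $\int f\,\Theta\,dv=\Phi(\rho,u)$.

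At $t=0$, the map $a\mapsto u$ is close to the identity in $C^{l+2}$, and $M$ vanishes to infinite order on $\partial\cA$. Hence $f(0)$ is a $C^{l+1}$ function, which tends to $f_{0,l}$ in $C^l$ as $\eps\to0$, with uniformly bounded support. The force $-\nabla p$ belongs to $C_tC_x^{l+1}$. By uniqueness for the linear Vlasov equation, $f$ is obtained by transporting $f(0)$ along the characteristics. It is therefore a classical solution, of class $C^l$ in $(x,v)$.

Choose $\eps$ so small that $t_\eps\le1/l$ and $\|f(0)-f_{0,l}\|_{H^l_l}\le1/l$. We have
\[
\iint\big(f(t_\eps)-f_{0,l}\big)\Theta\,dv\,dx\ge\delta_0 .
\]
Since $f_{0,l}\to f_0$, Theorem~\ref{t-vlasov} follows after replacing $\Theta$ by $2\Theta/\delta_0$ and discarding the first terms of the sequence. \qed

\end{document}
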